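# Equivalences between pinning and ridge regularization, and localization of the membrane model in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an arbitrarily weak pinning potential localizes the membrane model in dimensions two and three. For every pinning strength $\varepsilon>0$, the field has bounded variance, an infinite-volume limit, and exponentially decaying covariances. These properties were previously known in dimensions $d\ge4$. As $\varepsilon\to0$, the variance has order $\varepsilon^{-2}$ for $d=2$ and $\varepsilon^{-2/5}$ for $d=3$, and the decay length is at most of order $\varepsilon^{-1}$ and $\varepsilon^{-2/5}$, respectively. The proof treats the pinned sites as a random subsample and compares subsampling with ridge regularization along a path of pinning strengths. The comparison holds for every nondegenerate Gaussian vector and needs no random walk representation. It also identifies the effective mass of the pinned field up to a factor $1+o(1)$, for the free field in $d\ge2$ and the membrane model in $d\ge4$.

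## 1 Introduction

The membrane model is the Gaussian field on $\mathbb Z^d$ with energy $\frac12\sum_x(\Delta\varphi_x)^2$. It describes a surface governed by bending rigidity, and its physical dimension is $d=2$. For $d\le4$, its variance diverges with the volume. The pinning problem asks whether a small reward $\varepsilon$ for touching height zero stops this divergence and produces exponential decay of correlations.

For the Gaussian free field, the answer has long been known to be yes [3, 4, 5, 6]. Those proofs rely on correlation inequalities for the heights and on random walk representations, neither of which is available for the membrane model. There the answer is known to be yes for $d\ge4$ [8, 10], and no for $d=1$ and small $\varepsilon$ [7].

We approach the problem through an idea from regression. Patil and Du [1] showed that an ensemble of ridgeless fits on random subsamples is equivalent to one ridge fit on the full data. Their equivalence holds along a path on which subsample size is traded against penalty, and they use it to transfer monotonicity from one estimator to the other. A pinned field has the same structure. It is an average of Gaussian fields conditioned to vanish on a random subsample of sites, while adding a mass to the field is a ridge penalty. This view bears on two open questions.

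(a) **The low dimensions.** For $d=2,3$, Sakagawa [9] proved that the pinned membrane has positive free energy. Is its variance bounded uniformly in the volume, and do its covariances decay exponentially? If so, on what scales? To our knowledge, these questions have remained open.

(b) **The effective mass.** In the dimensions treated in [6, 10], the pinned field resembles a massive field up to unspecified constants. Is its covariance asymptotically equal to a massive covariance, and with which mass?

We answer both questions. Table 1 compares the results with earlier ones.

**Table 1.** Results for small pinning strength $\varepsilon$.

| Work | Model | Variance | Exponential decay | Comparison with a massive covariance |
|---|---|---|---|---|
| [6] | free field, $d\ge2$ | error $O(\log\log\frac1\varepsilon)$ for $d=2$ | yes | |
| [8] | membrane, $d\ge5$ | bounded | yes | |
| [9] | membrane, $d\ge2$ | (free energy only) | | |
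| [10] | membrane, $d\ge4$ | error $O(\log\log\frac1\varepsilon)$ for $d=4$ | yes | |
| This work | membrane, $d=2,3$ | sharp order | yes | up to constants |
| This work | free field, $d\ge2$; membrane, $d\ge4$ | error $o(1)$ | see [6, 10] | up to $1+o(1)$ |

### 1.1 Summary of contributions

1. **General comparisons.** For any Gaussian vector, we bound the pinned covariance above and below by ridge resolvents (Theorems 1 and 2). We also bound the probability that a given set contains no pinned site.

2. **Lattice equivalences.** For the field with precision $(-\Delta)^\kappa$, weak pinning localizes if $\kappa<3d/2$ and fails to do so if $\kappa>3d/2$ (Proposition 3). The pinned and massive covariances agree up to constants for the membrane in $d=2,3$ (Theorem 4). They agree asymptotically for the membrane in $d\ge4$ and the free field in $d\ge2$ (Theorem 5).

3. **Implications.** For the membrane in $d=2,3$, we prove exponential decay and find the sharp orders of the variance, susceptibility, and tail exponent (Theorem 6). In the critical dimensions, we expand the variance up to an error $o(1)$ (Corollary 7).

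### 1.2 Related work

**Pinning of gradient fields.** Localization and exponential decay in two dimensions were established in [3, 4, 5]. Bolthausen and Velenik [6] found the dependence on $\varepsilon$. In particular, their decay rate for $d=2$ has order $\varepsilon^{1/2}|\log\varepsilon|^{-3/4}$.

**Pinning of membranes.** Caravenna and Deuschel [7] found a phase transition at positive $\varepsilon$ for $d=1$. Bolthausen, Cipriani and Kurt [8] proved exponential decay for $d\ge5$. The closest work is that of Schweiger [10], who treated $d\ge4$, obtained quantitative bounds, and constructed the infinite-volume limit. We use his observation that the pinned set satisfies the FKG inequality. As in [8, 10], we derive decay from energy estimates in regions that contain enough pinned sites.

**Subsampling and ridge.** The equivalences in [1, 2] concern random features and uniform subsampling. Here the design is deterministic and the sampled sites are dependent, so we use the idea of [1] but none of its theorems. For determinantal subsampling, the equivalence is an exact identity [12]. The pinned set instead has weights given by a determinant to the power $-1/2$.

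**Other ingredients.** Our path inequality combines a Russo-type formula for FKG measures (see [15]) with a convexity bound on an expected Schur complement, similar to the one used for randomly pivoted Cholesky in [13]. The weighted energy estimate follows Agmon [14].

## 2 Notation and preliminaries

**Pinned fields.** Let $V$ be finite, let $Q$ be a positive definite $V\times V$ matrix, and put $K=Q^{-1}$. The pinned field has law proportional to
$$
e^{-\langle\varphi,Q\varphi\rangle/2}\prod_{x\in V}\big(d\varphi_x+\varepsilon\,\delta_0(d\varphi_x)\big).
$$
Throughout, $t=\varepsilon/\sqrt{2\pi}$. Expanding the product shows that the pinned set $A=\{x:\varphi_x=0\}$ has law
$$
\zeta(A)\propto t^{|A|}\det(Q_{V\setminus A})^{-1/2}. \tag{1}
$$
Given $A$, the field is centered Gaussian with covariance $G_A$, the inverse of the principal submatrix $Q_{V\setminus A}$ padded with zeros. We write $\Gamma=\mathbb E\,G_A$ for the covariance of $\varphi$ and $p_x=\mathbb P(x\in A)$. The symbol $\preceq$ denotes the order of quadratic forms.

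We use the variational formulas
$$
\langle v,G_Av\rangle=\max_{u|_A=0}\big\{2\langle v,u\rangle-\langle u,Qu\rangle\big\},\qquad G_A(x,x)=\max_{u|_A=0}\frac{u(x)^2}{\langle u,Qu\rangle}. \tag{2}
$$
They show that $G_A$ decreases as $A$ grows. For $x\notin A$, the Schur complement formula and Cramer's rule give
$$
G_{A\cup x}=G_A-\frac{G_Ae_xe_x^\top G_A}{G_A(x,x)},\qquad \frac{\zeta(A\cup x)}{\zeta(A)}=\frac{t}{\sqrt{G_A(x,x)}}. \tag{3}
$$
In particular,
$$
p_x=t\,\mathbb E\big[G_A(x,x)^{-1/2};\,x\notin A\big]. \tag{4}
$$

**Monotonicity.** The FKG theorem [11] states that if $\zeta(A\cup x)/\zeta(A)$ increases with $A$ for every $x$, then increasing functions of $A$ are nonnegatively correlated. By (3), this applies to $\zeta$. It also applies after conditioning on the status of some sites, and when $t^{|A|}$ is replaced by $\prod_{x\in A}t_x$. The derivative of $\mathbb Ef(A)$ in $\log t_x$ is $\operatorname{Cov}(f(A),1_{x\in A})$, so $A$ is stochastically increasing in each $t_x$.

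**Ensemble and ridge estimators.** Let $M_A$ be $(K_A)^{-1}$ padded with zeros. Then $G_A=K-KM_AK$, and $I-G_AQ=KM_A$ is the kernel ridgeless smoother fitted on the subsample $A$. Thus $I-\Gamma Q$ is the full-ensemble ridgeless smoother. Similarly, $I-(Q+\lambda)^{-1}Q$ is the kernel ridge smoother with penalty $1/\lambda$. An equivalence between the two estimators is therefore a comparison of $\Gamma$ with the massive covariance $(Q+\lambda)^{-1}$.

**Lattice fields.** On $\mathbb Z^d$, let $\Delta u(x)=\sum_{y\sim x}(u(y)-u(x))$ and $Q=(-\Delta)^\kappa$ with $\kappa>0$. The free field is $\kappa=1$ and the membrane is $\kappa=2$. In a finite set $\Lambda$ we use the principal submatrix $Q_\Lambda$, so the field vanishes on $\bar A=A\cup\Lambda^c$. We write $\mathbb P_\Lambda$ and $\Gamma_\Lambda$ for its law and covariance. Put
$$
g(u)=(Q+u)^{-1}(0,0)=\int_{[-\pi,\pi]^d}\frac{(2\pi)^{-d}\,dk}{\omega(k)^\kappa+u},\qquad \omega(k)=\sum_{i=1}^d4\sin^2\frac{k_i}2 .
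$$
By (2), $(Q_\Lambda+u)^{-1}\preceq(Q+u)^{-1}$ on vectors supported in $\Lambda$. As $u\to0$, the function $g$ has a finite limit if $2\kappa<d$, is asymptotic to a multiple of $\log(1/u)$ if $2\kappa=d$, and has order $u^{d/(2\kappa)-1}$ if $2\kappa>d$.

We write $|x|$ for the sup norm on $\mathbb Z^d$. Positive constants $c,C$ depend only on $d$ and $\kappa$ and may change from line to line.

## 3 General comparisons between pinning and ridge regularization

A heuristic calibration predicts the correct penalty. As in [1], match the subsample size with the degrees of freedom of ridge regression. The density of pinned sites should then be $\lambda g(\lambda)$. By (4), it should also be about $t\,g(\lambda)^{-1/2}$. This suggests $t\approx\lambda g(\lambda)^{3/2}$. Our first result makes an integrated form of this relation rigorous.

**Theorem 1** (Pinning regularizes at least as much as ridge). *Let $Q$ be any positive definite matrix on a finite set $V$. Let $g:(0,\infty)\to(0,\infty)$ be continuous and nonincreasing, with*
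$$
g(u)\ge\max_x\,(Q+u)^{-1}(x,x)\quad\text{and}\quad\int_0^1g(u)^{3/2}\,du<\infty .
$$
*For $t>0$, define $\lambda(t)$ and $\rho_*(t)$ by*
$$
\int_0^{\lambda(t)}\Big(g(u)^{3/2}+\tfrac32\,t\,g(u)\Big)du=t,\qquad \rho_*(t)=\frac{t}{\sqrt{g(\lambda(t))}+\frac32t}. \tag{5}
$$
*Then, for all $x\in V$ and $E\subseteq V$,*
$$
\Gamma\preceq(Q+\lambda(t))^{-1},\qquad p_x\ge\rho_*(t),\qquad \mathbb P(A\cap E=\emptyset)\le\exp\Big(-|E|\int_0^t\rho_*(s)\,\frac{ds}s\Big).
$$

Equation (5) has a unique solution because $g(u)\ge(\|Q\|+u)^{-1}$. The curve $(t,\lambda(t))$ plays the role of the equivalence path. The theorem makes no assumption on the signs, range, or symmetries of $Q$, and the volume enters only through $g$.

The next result goes in the opposite direction.

**Theorem 2** (Pinning regularizes at most as much as ridge). *Let $0\prec Q\preceq(2\tau)^{-1}I$, and set*
$$
m_x=t\,\mathbb E\big[G_A(x,x)^{-3/2};\,x\notin A\big]+t^2/\tau^2 .
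$$
*If $\tau m_x<1$ for all $x$, then*
$$
\Gamma\succeq\Big(Q+\operatorname{diag}\Big(\frac{m_x}{1-\tau m_x}\Big)\Big)^{-1}.
$$

The two theorems nearly agree when $t$ is small and $G_A(x,x)$ concentrates.

## 4 Equivalences for lattice fields

We first determine when weak pinning localizes. The limit $\rho=\lim_{\Lambda\uparrow\mathbb Z^d}\mathbb P_\Lambda(x\in A)$ always exists and does not depend on $x$ (see Appendix B).

**Proposition 3** (Threshold for localization).

1. *If $\kappa<3d/2$, then for every $\varepsilon>0$ we have $\sup_{\Lambda,x}\Gamma_\Lambda(x,x)<\infty$ and $\rho>0$. As $\Lambda\uparrow\mathbb Z^d$, the laws $\mathbb P_\Lambda$ converge weakly to a translation-invariant law $\mathbb P_\infty$ with covariance $\Gamma_\infty=\lim\Gamma_\Lambda$.*
2. *If $\kappa>3d/2$, then for all sufficiently small $\varepsilon$ we have $\rho=0$ and $\Gamma_\Lambda(0,0)\to\infty$.*

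The membrane falls in the first case exactly when $d\ge2$. For $d\in\{2,3\}$, define the length
$$
\ell=\max\big\{1,\ \varepsilon^{-2/(3d-4)}\big\}.
$$

**Theorem 4** (Equivalence for the membrane in dimensions two and three). *Let $\kappa=2$ and $d\in\{2,3\}$. For every $\varepsilon>0$, every finite $\Lambda$, and every $E\subseteq\Lambda$,*
$$
\Gamma_\Lambda\preceq(Q_\Lambda+c\ell^{-4})^{-1},\qquad \mathbb P_\Lambda(A\cap E=\emptyset)\le e^{-c|E|/\ell^d}. \tag{6}
$$
*Moreover, there is $\varepsilon_0>0$ such that, for $\varepsilon\le\varepsilon_0$,*
$$
c\,(\Delta^2+\ell^{-4})^{-1}\preceq\Gamma_\infty\preceq C\,(\Delta^2+\ell^{-4})^{-1},\qquad c\ell^{-d}\le\rho\le C\ell^{-d}. \tag{7}
$$

In and above the critical dimension, the equivalence is asymptotically exact.

**Theorem 5** (Exact equivalence). *Let $\kappa\in\{1,2\}$ and $d\ge2\kappa$, and put $\lambda_\varepsilon=t\,g(t)^{-3/2}$. For every $\delta\in(0,1)$ and all sufficiently small $\varepsilon$,*
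$$
\big(Q+(1+\delta)\lambda_\varepsilon\big)^{-1}\preceq\Gamma_\infty\preceq\big(Q+(1-\delta)\lambda_\varepsilon\big)^{-1}.
$$

In other words, the spectral density of the pinned field is $1/(\omega(k)^\kappa+(1+o(1))\lambda_\varepsilon)$, uniformly over frequencies.

## 5 Implications of equivalences

The second bound in (6) shows that large regions without pinned sites are as rare as under independent subsampling with density of order $\ell^{-d}$. Together with (7), it answers question (a).

**Theorem 6** (Localization of the membrane in dimensions two and three). *Let $\kappa=2$ and $d\in\{2,3\}$. For every $\varepsilon>0$ and every finite $\Lambda$,*
$$
|\Gamma_\Lambda(x,y)|\le C\,\ell^{4-d}\,e^{-c|x-y|/\ell}, \tag{8}
$$
*and the same bound holds for $\Gamma_\infty$. For sufficiently small $\varepsilon$,*
$$
c\ell^{4-d}\le\Gamma_\infty(0,0)\le C\ell^{4-d},\qquad c\ell^4\le\sum_x\Gamma_\infty(0,x)\le C\ell^4, \tag{9}
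$$
*and, for all $T\ge1$,*
$$
c\,e^{-CT^{d/2}}\le\mathbb P_\infty\big(|\varphi_0|\ge T\ell^{(4-d)/2}\big)\le C\,e^{-cT^{d/2}}. \tag{10}
$$

The resulting orders are as follows.

| | Length $\ell$ | Variance | Density $\rho$ | Susceptibility |
|---|---|---|---|---|
| $d=2$ | $\varepsilon^{-1}$ | $\varepsilon^{-2}$ | $\varepsilon^{2}$ | $\varepsilon^{-4}$ |
| $d=3$ | $\varepsilon^{-2/5}$ | $\varepsilon^{-2/5}$ | $\varepsilon^{6/5}$ | $\varepsilon^{-8/5}$ |

The length in (8) is optimal among bounds whose prefactor has the order of the variance. Indeed, summing such a bound with a length $o(\ell)$ would contradict (9).

Theorem 5 also sharpens the variance asymptotics of [6] and [10], whose error terms have order $\log\log(1/\varepsilon)$.

**Corollary 7** (Variance in the critical dimension). *Let $(\kappa,d)=(1,2)$ or $(2,4)$, and put $a_2=1/(4\pi)$ and $a_4=1/(32\pi^2)$. There is a constant $a_d'$ such that, as $\varepsilon\to0$,*
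$$
\Gamma_\infty(0,0)=a_d\Big(\log\frac1\varepsilon+\frac32\log\log\frac1\varepsilon\Big)+a_d'+o(1).
$$

## 6 Discussion

Theorem 1 replaces the random walk arguments for pinning by a comparison with ridge regularization. Its only input is the diagonal of the ridge resolvent, so it also applies to long-range interactions and to general graphs. Three questions remain.

**The marginal case.** Proposition 3 does not cover $\kappa=3d/2$, where the integral in (5) diverges logarithmically.

**The asymptotic decay rate.** We prove that (8) is optimal only in the sense described after Theorem 6. Membrane covariances can change sign, and we do not prove a pointwise lower bound at large distances.

**Scaling limits.** The tails in (10) are not Gaussian. The equivalence in $d=2,3$ therefore concerns covariances and does not extend to laws. We have not identified the limit of the field at scale $\ell$.

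---

# Supplementary material

### Notation

Let $\partial_iu(x)=u(x+e_i)-u(x)$, $|\nabla u|^2=\sum_i(\partial_iu)^2$, and $|\nabla^2u|^2=\sum_{i,j}(\partial_i\partial_ju)^2$. Norms $\|\cdot\|$ of functions are $\ell^2(\mathbb Z^d)$ norms. By Fourier transform,
$$
\langle\Delta u,\Delta w\rangle=\sum_{i,j}\langle\partial_i\partial_ju,\partial_i\partial_jw\rangle .
$$
The discrete product rule reads
$$
\begin{aligned}
\partial_i\partial_j(\eta u)(x)={}&\eta(x+e_i+e_j)\,\partial_i\partial_ju(x)+\partial_j\eta(x+e_i)\,\partial_iu(x)\\
&+\partial_i\eta(x+e_j)\,\partial_ju(x)+\partial_i\partial_j\eta(x)\,u(x).
\end{aligned} \tag{11}
$$

We use two kinds of cutoff functions.

**Bumps.** Fix a smooth $b:\mathbb R^d\to[0,1]$ with compact support in $(-1,1)^d$ and $b(0)=1$. Put $b_r(x)=b(x/r)$ for $r\ge1$.

**Partitions of unity.** For an integer $L\ge4$ and $z\in\mathbb Z^d$, let
$$
B_z=Lz+\{0,\dots,L-1\}^d,\qquad N_r(z)=\bigcup_{|z'-z|\le r}B_{z'} .
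$$
Let $\nu$ be the uniform probability on $\{x:|x|\le\lfloor L/4\rfloor\}$, and put $\chi_z=1_{B_z}*\nu*\nu$. Then $\sum_z\chi_z=1$, and $\chi_z$ is supported within distance $L/2$ of $B_z$. Since $\sum_x|\partial_i\nu(x)|\le C/L$, any sum $\eta$ of distinct functions $\chi_z$ satisfies
$$
0\le\eta\le1,\qquad|\nabla\eta|\le C/L,\qquad|\nabla^2\eta|\le C/L^2. \tag{12}
$$
The bump $b_L$ also satisfies (12).

### Organization

| Appendix | Results proved | Technical lemmas |
|---|---|---|
| A | Theorems 1 and 2 | A.1, A.2 |
| B | Proposition 3, Theorems 4 and 5 | B.1, B.2 |
| C | Theorem 6, Corollary 7 | C.1, C.2, C.3 |

## A Proofs of results in Section 3

### A.1 Proof of Theorem 1

**Part (1): Covariance.** The matrix $\Gamma(s)$ at strength $s\ge0$ is smooth in $s$ and positive definite, with $\Gamma(0)=K$. Put $h(s)=\max_x\Gamma(s)(x,x)$. Lemmas A.1 and A.2 give, for $s>0$,
$$
\frac{d}{ds}\Gamma^{-1}=-\Gamma^{-1}\Gamma'\Gamma^{-1}\succeq\operatorname{diag}\Big(\frac{p_x}{s\,\Gamma(x,x)}\Big)\succeq\frac{I}{h(s)^{3/2}+\frac32s\,h(s)} .
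$$
Define $\mu(s)=\int_0^s\big(h(r)^{3/2}+\frac32r\,h(r)\big)^{-1}dr$. Integration gives $\Gamma(s)^{-1}\succeq Q+\mu(s)$, and hence $h(s)\le g(\mu(s))$. For $0<s\le t$, it follows that
$$
\mu'(s)\Big(g(\mu(s))^{3/2}+\tfrac32\,t\,g(\mu(s))\Big)\ge1 .
$$
Integrating over $s\in(0,t)$ and comparing with (5) gives $\mu(t)\ge\lambda(t)$. Thus $\Gamma(t)\preceq(Q+\lambda(t))^{-1}$.

**Part (2): Density.** Part (1) gives $\Gamma(x,x)\le g(\lambda(t))$. Lemma A.2 then gives $p_x\ge\rho_*(t)$.

**Part (3): Sets without pinned sites.** Give strength $s\in[0,t]$ to the sites of $E$ and strength $t$ to the others. Let $Z(s)$ be the sum of the corresponding weights in (1). Then $\mathbb P(A\cap E=\emptyset)=Z(0)/Z(t)$, and $sZ'(s)/Z(s)$ is the expectation of $|A\cap E|$ in this model.

By monotonicity, this expectation can only decrease if all strengths are lowered to $s$. By Part (2), it is therefore at least $|E|\rho_*(s)$. Integrating $Z'/Z$ over $(0,t)$ finishes the proof. ∎

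### A.2 Proof of Theorem 2

**Part (1): A smooth mixture with the same weights.** Put $K'=K-\tau I\succ0$, and let $\gamma_\tau$ be the $N(0,\tau)$ density. Define $f=1+\varepsilon\gamma_\tau$, and let $\psi$ have density
$$
q(\psi)\propto e^{-\langle\psi,K'^{-1}\psi\rangle/2}\prod_xf(\psi_x).
$$
Expanding the product writes $q$ as a mixture of centered Gaussians indexed by $A\subseteq V$. The weight of $A$ is proportional to
$$
t^{|A|}\det(\tau I+K'_A)^{-1/2}=t^{|A|}\det(K_A)^{-1/2}.
$$
By Jacobi's identity $\det K_A=\det Q_{V\setminus A}/\det Q$, the normalized weights are exactly $\zeta(A)$. By the Woodbury identity, component $A$ has covariance $K'-K'M_AK'$. With $M=\mathbb EM_A$, we obtain
$$
\operatorname{Cov}(\psi)=K'-K'MK',\qquad\Gamma=K-KMK. \tag{13}
$$

**Part (2): Fisher information.** For $x\notin A$, the coordinate $\psi_x$ has variance $G_A(x,x)-\tau$ in component $A$. The mean of $f''(\psi_x)$ in that component is therefore
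$$
\varepsilon\,\gamma''_{G_A(x,x)}(0)=-t\,G_A(x,x)^{-3/2}.
$$
Dividing $q$ by $f(\psi_x)$ retains exactly the components with $x\notin A$. Hence
$$
-\mathbb E\,\frac{f''}{f}(\psi_x)=t\,\mathbb E\big[G_A(x,x)^{-3/2};\,x\notin A\big].
$$
Also $|f'/f|\le|f'|\le t/\tau$. Writing $W=\operatorname{diag}(m_x)$, we conclude that $\mathbb E[-\nabla^2\log q]\preceq K'^{-1}+W$.

**Part (3): Conclusion.** The score $S=-\nabla\log q$ satisfies $\mathbb E[\psi S^\top]=I$ and $\mathbb E[SS^\top]=\mathbb E[-\nabla^2\log q]$, by integration by parts. The Cauchy–Schwarz inequality gives the Cramér–Rao bound
$$
\operatorname{Cov}(\psi)\succeq(K'^{-1}+W)^{-1}=K'-K'(K'+W^{-1})^{-1}K'.
$$
By (13), $M\preceq(K'+W^{-1})^{-1}=(K+\widetilde W^{-1})^{-1}$, where $\widetilde W=W(I-\tau W)^{-1}$. Using (13) again,
$$
\Gamma\succeq K-K(K+\widetilde W^{-1})^{-1}K=(Q+\widetilde W)^{-1}.\qquad∎
$$

### A.3 Technical lemmas

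**Lemma A.1** (Path inequality). *For $t>0$,*
$$
t\,\frac{d\Gamma}{dt}\preceq-\Gamma\operatorname{diag}\Big(\frac{p_x}{\Gamma(x,x)}\Big)\Gamma .
$$

*Proof.* Fix $v$ and let $F(A)=\langle v,G_Av\rangle$, a decreasing function of $A$. By (1),
$$
t\frac{d}{dt}\mathbb EF=\sum_x\operatorname{Cov}(1_{x\in A},F)=\sum_xp_x(1-p_x)\big(\mathbb E[F\mid x\in A]-\mathbb E[F\mid x\notin A]\big).
$$
The function $w(A)=G_A(x,x)^{-1/2}$ is increasing on sets that avoid $x$. By (3) and the FKG inequality,
$$
\mathbb E[F\mid x\in A]=\frac{\mathbb E[w(A)F(A\cup x)\mid x\notin A]}{\mathbb E[w(A)\mid x\notin A]}\le\mathbb E[F(A\cup x)\mid x\notin A].
$$
The rank-one formula in (3) now gives
$$
\operatorname{Cov}(1_{x\in A},F)\le-p_x\,\mathbb E\Big[\frac{(G_Av)(x)^2}{G_A(x,x)};\,x\notin A\Big]\le-p_x\,\frac{(\Gamma v)(x)^2}{\Gamma(x,x)} .
$$
The last step is Cauchy–Schwarz, using that row $x$ of $G_A$ vanishes when $x\in A$. Sum over $x$. ∎

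**Lemma A.2** (Pinning probability). *We have $p_x\ge t\big/\big(\sqrt{\Gamma(x,x)}+\frac32t\big)$.*

*Proof.* Note that $\mathbb E[G_A(x,x)\mid x\notin A]=\Gamma(x,x)/(1-p_x)$. Jensen's inequality in (4) gives
$$
p_x\ge\frac{t(1-p_x)^{3/2}}{\sqrt{\Gamma(x,x)}}\ge\frac{t(1-\frac32p_x)}{\sqrt{\Gamma(x,x)}} .
$$
Rearranging proves the claim. ∎

## B Proofs of results in Section 4

For $\Lambda\subseteq\Lambda'$, the law of $\bar A$ under $\mathbb P_\Lambda$ is its law under $\mathbb P_{\Lambda'}$ conditioned on $\Lambda'\setminus\Lambda\subseteq A$. By FKG, $\bar A$ is stochastically decreasing in $\Lambda$. Expectations of monotone functions of $\bar A$ therefore have limits as $\Lambda\uparrow\mathbb Z^d$. These limits do not depend on the exhaustion, so they are translation invariant. In particular, $\rho$ is well defined.

### B.1 Proof of Proposition 3

**Case (1).** If $\kappa<3d/2$, then $g^{3/2}$ is integrable at zero. Theorem 1 gives $\Gamma_\Lambda(x,x)\le g(\lambda(t))$ and $\rho\ge\rho_*(t)>0$.

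For finitely supported $v$, the variable $X_\Lambda=\langle v,G_Av\rangle$ is stochastically increasing in $\Lambda$ and has bounded mean. It therefore converges in law to a finite variable $X$, with $\mathbb EX=\lim\mathbb EX_\Lambda$ by monotone convergence. Under $\mathbb P_\Lambda$, the variable $\langle v,\varphi\rangle$ is distributed as $\sqrt{X_\Lambda}$ times an independent standard Gaussian. It thus converges in law, together with its variance. The Cramér–Wold theorem gives the claim.

**Case (2).** Here $\alpha=\kappa-d/2>d$, so the sum in Lemma B.2 is bounded uniformly in $R$. For small $t$, that lemma gives $\rho\le CtR^{-\alpha}$ for every $R$, and so $\rho=0$. Hence $\operatorname{dist}(0,\bar A)\to\infty$ in probability, and (14) below gives $\Gamma_\Lambda(0,0)\to\infty$. ∎

### B.2 Proof of Theorem 4

**Part (1): The bounds (6).** By monotonicity in $t$, we may assume $\varepsilon\le1$. Apply Theorem 1 with the majorant $Cu^{-(4-d)/4}$ of $g$. Equation (5) becomes
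$$
C_1\lambda^{(3d-4)/8}+C_2\,t\,\lambda^{d/4}=t .
$$
Hence $\lambda(t)\ge c\,t^{8/(3d-4)}\ge c\ell^{-4}$, and $\rho_*(t)\ge c\,t^{2d/(3d-4)}$. The latter bound holds at all smaller strengths too, so $\int_0^t\rho_*(s)\,ds/s\ge c\ell^{-d}$. This proves (6). It also proves the upper bound on $\Gamma_\infty$ and the lower bound on $\rho$ in (7).

**Part (2): Upper bound on the density.** Apply Lemma B.2 with $\alpha=(4-d)/2$. Since $d-\alpha=(3d-4)/2>0$,
$$
\rho\le C\varepsilon R^{-\alpha}+C\varepsilon R^{(3d-4)/2}\rho .
$$
Take $R=\lfloor c_1\ell\rfloor$, with $c_1$ small enough that the last term is at most $\rho/2$. For small $\varepsilon$ we have $R\ge1$, and so $\rho\le C\varepsilon\ell^{-\alpha}=C\ell^{-d}$.

**Part (3): Lower bound on the covariance.** Take $L=\lfloor c_2\ell\rfloor$, with $c_2$ small enough that $(3L)^d\rho\le1/2$. For small $\varepsilon$ we have $L\ge4$. Let $\eta$ be the sum of the $\chi_z$ over those $z$ for which $N_1(z)\cap\bar A=\emptyset$. Then $\eta$ vanishes on $\bar A$.

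As $\Lambda\uparrow\mathbb Z^d$, the probability that $N_1(z)\cap\bar A=\emptyset$ tends to a number $q\ge1/2$ that does not depend on $z$. Hence $\mathbb E\eta(x)\to q$ for every $x$.

For finitely supported $v$ and $w$, use $\eta w$ as a test function in (2). Lemma B.1 gives
$$
\langle v,G_Av\rangle\ge2\langle v,\eta w\rangle-C\langle w,(\Delta^2+L^{-4})w\rangle .
$$
Take expectations, let $\Lambda\uparrow\mathbb Z^d$, and maximize over $w$. The result is
$$
\langle v,\Gamma_\infty v\rangle\ge\frac{q^2}{C}\,\langle v,(\Delta^2+L^{-4})^{-1}v\rangle .
$$
Since $L\ge c\ell$, this completes the proof of (7). ∎

### B.3 Proof of Theorem 5

As $u\to0$, the function $g$ either has a finite positive limit or is asymptotic to a multiple of $\log(1/u)$. In both cases, $\int_0^\lambda g^{3/2}\sim\lambda g(\lambda)^{3/2}$ and $\int_0^\lambda g\to0$ as $\lambda\to0$.

**Part (1): Upper bound.** At $\lambda=(1-\delta)\lambda_\varepsilon$ we have $g(\lambda)\sim g(t)$. The integral in (5) up to this $\lambda$ is therefore $(1-\delta+o(1))\,t$. Thus $\lambda(t)\ge(1-\delta)\lambda_\varepsilon$ for small $\varepsilon$, and Theorem 1 applies.

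**Part (2): Lower bound.** Put $\tau=\frac12(4d)^{-\kappa}$, so that $Q\preceq(2\tau)^{-1}I$. By (2), $G_A(x,x)\ge2\tau$ for $x\notin A$. Hence $p_x\le Ct$ and $m_x\le Ct$, uniformly in $x$ and $\Lambda$. Theorem 2 therefore applies for small $t$.

Set $R=\lfloor(t\log^2(1/t))^{-1/d}\rfloor$, and suppose that $\Lambda$ contains the ball of radius $R$ around $x$. This ball meets $A$ with probability at most
$$
CR^dt\le C/\log^2(1/t)=o\big(g(t)^{-3/2}\big).
$$

Suppose that it does not meet $A$. Fix $\delta'\in(0,1]$, and let $\lambda'=C_{\delta'}R^{-2\kappa}$, with $C_{\delta'}$ from Lemma B.1. Put $w=(Q+\lambda')^{-1}e_x$ and $u=b_R(\cdot-x)\,w$. Then $u$ vanishes on $\bar A$, $u(x)=g(\lambda')$, and
$$
\langle u,Qu\rangle\le(1+\delta')\langle w,(Q+\lambda')w\rangle=(1+\delta')\,g(\lambda').
$$
By (2), $G_A(x,x)\ge g(\lambda')/(1+\delta')$. Moreover, $g(\lambda')\sim g(t)$. If $d>2\kappa$, both sides tend to $g(0+)$, and if $d=2\kappa$, then $\lambda'$ has order $t\log^2(1/t)$.

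Combining the two cases and using $t^2=o(\lambda_\varepsilon)$, we get
$$
m_x\le\big((1+\delta')^{3/2}+o(1)\big)\lambda_\varepsilon .
$$
Choose $\delta'$ small. Then, for small $\varepsilon$, we have $m_x/(1-\tau m_x)\le(1+\delta)\lambda_\varepsilon$ at every $x$ whose $R$-ball lies in $\Lambda$. For finitely supported $v,w$ and large $\Lambda$, Theorem 2 now yields
$$
\langle v,\Gamma_\Lambda v\rangle\ge2\langle v,w\rangle-\big\langle w,(Q+(1+\delta)\lambda_\varepsilon)w\big\rangle .
$$
Let $\Lambda\uparrow\mathbb Z^d$ and maximize over $w$. ∎

### B.4 Technical lemmas

**Lemma B.1** (Cost of a cutoff). *Let $\kappa\in\{1,2\}$, let $\eta$ satisfy (12), and let $\delta\in(0,1]$. There is $C_\delta$ such that, for all $w\in\ell^2(\mathbb Z^d)$,*
$$
\langle\eta w,Q\eta w\rangle\le(1+\delta)\langle w,Qw\rangle+C_\delta L^{-2\kappa}\|w\|^2 .
$$

*Proof.* For $\kappa=1$, the product rule gives $\|\nabla(\eta w)\|\le\|\nabla w\|+CL^{-1}\|w\|$. For $\kappa=2$, (11) gives
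$$
\|\nabla^2(\eta w)\|\le\|\nabla^2w\|+CL^{-1}\|\nabla w\|+CL^{-2}\|w\|,
$$
and $\|\nabla w\|^2=\langle w,-\Delta w\rangle\le\|w\|\,\|\nabla^2w\|$. In both cases, square and apply Young's inequality. ∎

**Lemma B.2** (Self-bounding of the density). *Suppose $\alpha=\kappa-d/2>0$. Then*
$$
G_A(x,x)\ge c\operatorname{dist}(x,\bar A)^{2\alpha}, \tag{14}
$$
*and, for every integer $R\ge1$,*
$$
\rho\le Ct\Big(R^{-\alpha}+\rho\sum_{1\le|y|\le R}|y|^{-\alpha}\Big).
$$

*Proof.* Fix an integer $j\ge\kappa$. Smoothness of $b$ gives $\|b_r\|^2\le Cr^d$ and $\langle b_r,(-\Delta)^jb_r\rangle\le Cr^{d-2j}$. Hölder's inequality in Fourier space then gives $\langle b_r,Qb_r\rangle\le Cr^{d-2\kappa}$. For $x\notin\bar A$, using $b_r(\cdot-x)$ with $r=\operatorname{dist}(x,\bar A)$ in (2) proves (14).

If $\Lambda$ contains the $R$-ball around $0$ and $0\notin A$, then
$$
\operatorname{dist}(0,\bar A)^{-\alpha}\le R^{-\alpha}+\sum_{1\le|y|\le R}1_{y\in A}\,|y|^{-\alpha}.
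$$
Insert this and (14) in (4), and let $\Lambda\uparrow\mathbb Z^d$. ∎

## C Proofs of results in Section 5

Except in the proof of Corollary 7, we take $\kappa=2$ and $d\in\{2,3\}$. Fix a box size $L\ge4$. Call a box *vacant* if it misses $\bar A$. A vacant box lies in $\Lambda$, so (6) gives, for any $j$ distinct boxes,
$$
\mathbb P_\Lambda(\text{all }j\text{ boxes are vacant})\le e^{-cj(L/\ell)^d}. \tag{15}
$$
Call $z$ *good* if no box $B_{z'}$ with $|z'-z|\le2$ is vacant, and *bad* otherwise.

Join $z$ and $z'$ by an edge when $|z-z'|=1$. Give the edge length one if both endpoints are good, and length zero otherwise. Let $D$ be the resulting shortest-path pseudometric. Write $z_x$ for the index of the box containing $x$, and put $\mathcal E_z(u)=\sum_{x\in B_z}|\nabla^2u(x)|^2$.

### C.1 Proof of Theorem 6

**Part (1): Moments of the conditional variance.** If $z_x$ is good, then Lemma C.1 and (2) give $G_A(x,x)\le C_0L^{4-d}$. By (15), for every integer $L\ge4$,
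$$
\mathbb P_\Lambda\big(G_A(x,x)>C_0L^{4-d}\big)\le5^de^{-c(L/\ell)^d}. \tag{16}
$$
Since $\ell\ge1$, this implies $\mathbb E\,G_A(x,x)^2\le C\ell^{2(4-d)}$.

**Part (2): Exponential decay.** Take $L$ as in Lemma C.3, and let $u_x=G_A(\cdot,x)$. Then
$$
|G_A(x,y)|=|\langle\Delta u_x,\Delta u_y\rangle|\le\sum_z\mathcal E_z(u_x)^{1/2}\,\mathcal E_z(u_y)^{1/2}.
$$
For every $z$, we have $D(z_x,z_y)\le D(z_x,z)+D(z_y,z)$. Cauchy–Schwarz and Lemma C.2 therefore give
$$
|G_A(x,y)|\le C\,e^{-\theta D(z_x,z_y)/2}\sqrt{G_A(x,x)\,G_A(y,y)} .
$$
Put $n=|z_x-z_y|\ge|x-y|/L-1$. Lemma C.3 gives $\mathbb Ee^{-\theta D(z_x,z_y)}\le2e^{-\theta n/2}$. By Hölder's inequality and Part (1),
$$
\mathbb E|G_A(x,y)|\le C\ell^{4-d}e^{-\theta n/4}.
$$
Since $L\le C\ell$, this proves (8). The bound passes to $\Gamma_\infty$ by Proposition 3.

**Part (3): Variance and susceptibility.** By (7), $\Gamma_\infty(0,0)$ has the order of $g(\ell^{-4})$, which is $\ell^{4-d}$. By (8), the Fourier transform of $\Gamma_\infty(0,\cdot)$ is continuous. By (7), it is comparable to $(\omega(k)^2+\ell^{-4})^{-1}$ at every $k$. Setting $k=0$ completes the proof of (9).

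**Part (4): Tails.** Take $L=\lceil4\ell\sqrt T\rceil$. Then both $(L/\ell)^d$ and $T^2\ell^{4-d}/L^{4-d}$ have order $T^{d/2}$. The upper bound follows from (16) and the Gaussian tail bound conditional on $A$.

For the lower bound, FKG shows that the $L$-ball around $0$ misses $A$ with probability at least $\prod_{|y|\le L}(1-p_y)$. As $\Lambda\uparrow\mathbb Z^d$, this product tends to
$$
(1-\rho)^{(2L+1)^d}\ge e^{-CT^{d/2}},
$$
by (7) and because $\rho\le1/2$ for small $\varepsilon$. On this event, (14) gives $G_A(0,0)\ge cL^{4-d}$, and the Gaussian lower tail estimate applies. Both bounds pass to $\mathbb P_\infty$ by weak convergence, after adjusting constants. ∎

### C.2 Proof of Corollary 7

Here $2\kappa=d$, so $\omega(k)^\kappa=|k|_2^d\,(1+O(|k|_2^2))$. The difference
$$
\frac1{\omega(k)^\kappa+u}-\frac1{|k|_2^d+u}
$$
is bounded in absolute value by the integrable function $C|k|_2^{2-d}$. Dominated convergence gives
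$$
g(u)=a_d\log(1/u)+\mathrm{const}+o(1),
$$
where $a_d$ is $(2\pi)^{-d}$ times the volume of the Euclidean unit ball. Theorem 5 then gives $\Gamma_\infty(0,0)=g(\lambda_\varepsilon)+o(1)$. Finally,
$$
\log\frac1{\lambda_\varepsilon}=\log\frac1t+\frac32\log g(t)=\log\frac1\varepsilon+\frac32\log\log\frac1\varepsilon+\mathrm{const}+o(1).\qquad∎
$$

### C.3 Technical lemmas

**Lemma C.1** (Coercivity on good boxes). *If $z$ is good and $u$ vanishes on $\bar A$, then*
$$
L^{d-4}\max_{B_z}u^2+L^{-2}\sum_{B_z}|\nabla u|^2\le C\sum_{|z'-z|\le4}\mathcal E_{z'}(u).
$$

*Proof.* Let $N=N_4(z)$, and let $\mathcal E$ be the sum on the right. Choose an affine function $a$ such that $v=u-a$ and each $\partial_iv$ sum to zero over $N$. The Poincaré inequality on the cube $N$, applied first to $\partial_iv$ and then to $v$, gives
$$
\sum_N|\nabla v|^2\le CL^2\mathcal E,\qquad\sum_Nv^2\le CL^4\mathcal E .
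$$
Let $\eta=\sum_{|z'-z|\le3}\chi_{z'}$. Then $\eta=1$ on $N_2(z)$, and both $\eta v$ and $\nabla^2(\eta v)$ are supported in $N$. By (11) and (12),
$$
\langle\eta v,(\Delta^2+L^{-4})\eta v\rangle\le C\mathcal E .
$$
Every $w\in\ell^2$ satisfies $w(x)^2\le g(\lambda)\langle w,(\Delta^2+\lambda)w\rangle$. Taking $w=\eta v$ and $\lambda=L^{-4}$ gives $|v|\le H$ on $N_2(z)$, where $H^2=CL^{4-d}\mathcal E$. In particular, $|a|\le H$ at every zero of $u$ in $N_2(z)$.

Choose $j$ to maximize $|\partial_ja|$, and pick zeros $x^\pm\in B_{z\pm2e_j}$ of $u$. Their $j$th coordinates differ by at least $3L$, and their other coordinates differ by at most $L$. Since $d\le3$,
$$
2H\ge|a(x^+)-a(x^-)|\ge\big(3-(d-1)\big)L\,|\partial_ja|\ge L\,|\partial_ja| .
$$
The box $B_z$ also contains a zero of $u$, so $|a|\le7H$ on $B_z$. Combining the bounds on $v$ and $a$ proves the claim. ∎

**Lemma C.2** (Weighted energy). *There is a constant $\theta\in(0,1]$ such that, for all $A$ and $y$, the function $u=G_A(\cdot,y)$ satisfies*
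$$
\sum_ze^{\theta D(z_y,z)}\,\mathcal E_z(u)\le C\,G_A(y,y).
$$

*Proof.* We may assume $y\notin\bar A$, since otherwise $u=0$. Put $W_z=e^{\theta D(z_y,z)}$ and $\eta=\sum_zW_z\chi_z$.

At points within distance two of $B_z$, only the $\chi_{z'}$ with $|z'-z|\le1$ can be nonzero. At those points,
$$
\eta=W_z+\sum_{|z'-z|\le1}(W_{z'}-W_z)\chi_{z'},\qquad e^{-1}W_z\le\eta\le eW_z .
$$
For such $z'$, we have $|W_{z'}-W_z|\le2\theta W_z$. If $z$ is bad, then all edges at $z$ have length zero, and $W_{z'}=W_z$. By (11) and (12), for $x\in B_z$,
$$
\sum_{i,j}\partial_i\partial_ju\cdot\partial_i\partial_j(\eta u)\ge e^{-1}W_z|\nabla^2u|^2-C\theta\,W_z\,1_{z\text{ good}}\,|\nabla^2u|\Big(\frac{|\nabla u|}{L}+\frac{|u|}{L^2}\Big).
$$

The function $\eta u$ vanishes on $\bar A$. The sum of the left side over all $x$ is therefore
$$
\langle\Delta u,\Delta(\eta u)\rangle=\eta(y)u(y)\le e\,G_A(y,y).
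$$
On each good box, bound the error term by Cauchy–Schwarz and Lemma C.1. Since $W_z\le e^4W_{z'}$ for $|z'-z|\le4$, we obtain
$$
e^{-1}\sum_zW_z\mathcal E_z(u)\le e\,G_A(y,y)+C\theta\sum_zW_z\mathcal E_z(u).
$$
The sums are finite because $u$ has finite support, and $C$ does not depend on $\theta$. A small enough $\theta$ lets us absorb the last term. ∎

**Lemma C.3** (Growth of the distance). *There is a constant $k_0\ge4$ such that, for $L=\lceil k_0\ell\rceil$ and $|z-z'|=n\ge1$,*
$$
\mathbb P_\Lambda\big(D(z,z')\le n/2\big)\le e^{-n}.
$$

*Proof.* If $D(z,z')\le n/2$, some self-avoiding path of $n$ steps from $z$ has at least $n/2$ edges of length zero. Such a path has at least $n/4$ bad vertices. Each vacant box makes at most $5^d$ vertices bad. Hence at least $n/(4\cdot5^d)$ boxes are vacant among the at most $5^d(n+1)$ boxes within distance two of the path.

There are at most $3^{dn}$ paths. A union bound over paths and over sets of boxes, together with (15), bounds the probability by
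$$
3^{dn}\,2^{5^d(n+1)}\exp\Big(-\frac{c\,k_0^d\,n}{4\cdot5^d}\Big).
$$
This is at most $e^{-n}$ for all $n\ge1$ once $k_0$ is large enough. ∎
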